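\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Lf}{\mathcal{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\eu}{\mathsf{eu}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cusp}{Cusp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{subsection}
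\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\begin{document}

\title{On Harish-Chandra series for symplectic reflection algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strata of a symplectic reflection algebra are governed by smaller symplectic reflection algebras. At $t=0$, the normalized closure of any symplectic leaf of a Calogero--Moser space is again a Calogero--Moser space. The same holds for the leaves of the fixed locus of a finite group of linear symmetries, and for the principal component attached to a regular automorphism we compute the new parameter. This proves conjectures of Bonnaf\'e. At $t=1$, every primitive quotient of a rational Cherednik algebra is linked by a Morita context to a twisted rational Cherednik algebra of a relative group. This describes each Harish-Chandra series in category $\OO$ by means of a smaller category $\OO$.
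\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The simple objects of category $\OO$ for a rational Cherednik algebra fall into Harish-Chandra series. Each series grows by induction from a finite dimensional module for a parabolic subgroup. In \cite[Problem 4]{GL} Gordon and Losev ask for the structure of the part of cyclotomic category $\OO$ that grows from such a module. They observe that it has a quotient functor to the modules over a smaller Hecke algebra, which suggests that a smaller Cherednik algebra lies behind it.

At $t=0$ the series are replaced by the symplectic leaves of a Calogero--Moser space. There the suggestion has a precise form, a conjecture of Bonnaf\'e \cite{Bo1}: the normalized closure of a leaf is a smaller Calogero--Moser space. This conjecture is the geometric basis of the proposed dictionary between Calogero--Moser spaces and unipotent characters of finite reductive groups, \cite{Bo3}.

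We prove the conjecture and establish a counterpart at $t=1$. Neither proof uses the classification of reflection groups.
\begin{enumerate}
\item[(a)] At $t=0$ we degenerate a leaf closure to its asymptotic cone and normalize the whole family. The difficulty is that the special fibre of a normal family need not be normal. Here the symplectic form makes the canonical class trivial, and inversion of adjunction then forces normality.
\item[(b)] At $t=1$ we realize a primitive quotient by matrix differential operators on a stratum. Across each boundary hyperplane these operators define a difference module. We show that it is a sum of isomorphic modules of rank one, which determine the new parameters.
\end{enumerate}

\subsection{Calogero--Moser spaces}
Let $V$ be a complex symplectic vector space and let $G\subset\Sp(V)$ be a finite subgroup. We do not assume that $G$ is generated by symplectic reflections. A conjugation invariant function $c$ on the symplectic reflections determines the algebras $H_{t,c}(G,V)$ of \cite{EG}. The \emph{Calogero--Moser space} $X_c=X_c(G,V)$ is the spectrum of the centre of $H_{0,c}$. It is a Poisson deformation of $V/G$ with finitely many symplectic leaves.

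A \emph{parabolic} subgroup $P\subset G$ is the stabiliser of a vector. Write $V=V^P\oplus V_P$ as a $P$-module and put $N(P)=N_G(P)/P$. This group acts faithfully on $V^P$. It also acts on the finite set $\Cusp(P)$ of zero-dimensional leaves of $X_c(P,V_P)$. By \cite[Theorem 1.3.2]{Lo1}, the leaves of $X_c$ are labelled by the conjugacy classes of pairs $(P,p)$ with $p\in\Cusp(P)$.

When $V=\h\oplus\h^*$ and $G=W\subset\GL(\h)$ we speak of the \emph{Cherednik case}. Then $X_c$ carries a hamiltonian $\C^\times$-action, the \emph{Euler action}.

\subsection{Main results}

\begin{theoremA}
Let $\Lf\subset X_c(G,V)$ be the leaf labelled by $(P,p)$, and let $N_p\subset N(P)$ be the stabiliser of $p$. There is a parameter $c'$ such that the normalization of $\overline{\Lf}$ is isomorphic to $X_{c'}(N_p,V^P)$ as a Poisson variety. In the Cherednik case the isomorphism can be chosen equivariant for the Euler action.
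\end{theoremA}

Since $G$ is arbitrary, this also covers the leaves of the fixed locus $X_c^\tau$, where $\tau\in\Sp(V)$ has finite order, normalizes $G$ and preserves $c$; see Corollary \ref{fixed}. For complex reflection groups that statement is \cite[Conjecture B]{Bo1}, which grew out of the fixed point conjecture of Bonnaf\'e and Rouquier, \cite{BR}. The cases proved earlier rest on quiver varieties or on explicit calculation. They include smooth Calogero--Moser spaces \cite{BM}, the groups $G(\ell,1,n)$ \cite{Mak}, the examples in \cite{Bo1}, and the leaves for wreath products \cite{BMS}.
\medskip

Our second theorem computes $c'$ in the case that corresponds to principal $d$-Harish-Chandra series. Let $W\subset\GL(\h)$ be a complex reflection group. Suppose that $\tau\in\GL(\h)$ has finite order, normalizes $W$, preserves $c$, and is \emph{regular}: it fixes a vector whose stabiliser in $W$ is trivial. By \cite{Sp} the centralizer $W'=C_W(\tau)$ is a reflection group on $\h^\tau$.

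Each $\chi\in\Irr W$ determines a point $\zeta_\chi\in X_c$, and the fibres of $\chi\mapsto\zeta_\chi$ are the Calogero--Moser families. For a parabolic subgroup $Q$ and $\chi\in\Irr Q$, let $c_Q(\chi)$ be the value of the $c$-function, see \ref{rca}. If $\chi$ is $\tau$-stable we write $\tilde\chi$ for an extension of it to the group generated by $Q$ and $\tau$. Otherwise we set $\tilde\chi(\tau)=0$.

\begin{theoremB}
The variety $X_c^\tau$ has an irreducible component with normalization $\psi:X_{c'}(W',\h^\tau\oplus\h^{*\tau})\to X_c^\tau$, and the following hold.
\begin{enumerate}
\item For every $\zeta\in X_c$,
$$\sum_{\chi\in\Irr W,\ \zeta_\chi=\zeta}|\tilde\chi(\tau)|^2=\sum_{\varphi\in\Irr W',\ \psi(\zeta_\varphi)=\zeta}\varphi(1)^2.$$
\item Let $K\subset\h^\tau$ be a reflecting hyperplane of $W'$, with pointwise stabilisers $Q\subset W$ and $Q'\subset W'$. There is $r\in\C$ such that, as formal sums of points of $\C$,
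$$\sum_{\varphi\in\Irr Q'}[\,c'_{Q'}(\varphi)+r\,]=\sum_{\chi\in\Irr Q}|\tilde\chi(\tau)|^2\,[\,c_Q(\chi)\,].$$
\end{enumerate}
\end{theoremB}

The group $Q'$ is cyclic and the numbers $c'_{Q'}(\varphi)$ sum to zero. So (2) determines $c'$ up to permutations of these numbers, and such permutations do not change $X_{c'}$, \cite{BST}. Part (1) was conjectured in \cite{Bo2}. It shows that a family lies on the component exactly when it contains a character with $\tilde\chi(\tau)\ne0$. The sufficiency of this condition is proved in \cite{Bo2}.
\medskip

For the third theorem let $W$ be a complex reflection group and $H=H_{1,c}(W)$. Let $L$ be a finite dimensional simple module for the Cherednik algebra of a parabolic subgroup $P$, and let $N_L\subset N(P)$ be its stabiliser. The simple modules in the Harish-Chandra series of $(P,L)$ have a common annihilator $J$, and every primitive ideal of $H$ arises in this way. Let $\OO^J\subset\OO$ consist of the modules killed by $J$, and let $\OO^J_{\rm tor}$ consist of those whose support is smaller than $W\h^P$. The simple objects of $\OO^J/\OO^J_{\rm tor}$ are the members of the series.

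\begin{theoremC}
There is a rational Cherednik algebra $H'$ for $(N_L,\h^P)$, twisted by the Clifford cocycle of $L$, and a Morita context $(M,M^\vee)$ between $H/J$ and $H'$ with the following properties.
\begin{enumerate}
\item Both trace ideals are nonzero, and $M$ is finitely generated on each side.
\item Tensoring with $M$ and $M^\vee$ preserves categories $\OO$ and gives mutually inverse equivalences between $\OO(H')/\OO(H')_{\rm tor}$ and $\OO^J/\OO^J_{\rm tor}$.
\item If $J$ is maximal, then $M$ is projective over $H'$ and $H/J\cong\End_{H'}(M)$.
\end{enumerate}
\end{theoremC}

If the cocycle is trivial and $N_L$ is a reflection group, the category in (2) is the module category of a Hecke algebra of $N_L$, \cite{GGOR}. This holds in the setting of \cite[Problem 4]{GL}, where $W=G(\ell,1,n)$, $P=G(\ell,1,n_0)$ and $N_L=G(\ell,1,n-n_0)$.

The Hecke algebras of the series were identified by Wilcox \cite{Wi} in type $A$, and by Losev and Shelley-Abrahamson \cite{LS} for Coxeter groups. Theorem C lifts this description to the Cherednik algebras themselves and extends it to all $W$. The closest result at the level of algebras is that of Berest and Chalykh \cite{BC}, who attach ideals of Cherednik algebras to scalar deformed Calogero--Moser operators. We do not claim that the context is a Morita equivalence, and we do not decide the highest weight question in \cite[Problem 4]{GL}.

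\subsection{Structure of the paper}
Section \ref{S2} states the results that we use. Theorem A is proved in Section \ref{S3} and Theorem B in Section \ref{S4}. Section \ref{S5}, which is independent of these two, proves Theorem C. Section \ref{S6} lists some problems.

\subsection*{Notation}
We write $A^{\wedge x}$ for the completion of $A$ at a point $x$, and $D(U)$ for the algebra of differential operators on $U$. The set of vectors with stabiliser exactly $P$ is $V^P_\circ$, and similarly for $\h^P_\circ$. Fixed loci are given their reduced structure.

\section{Reminder on symplectic reflection algebras}\label{S2}

\subsection{The family $\bX_c$}\label{family}
Let $e\in\C G$ be the trivial idempotent. The centre of $H_{0,c}$ is isomorphic to $eH_{0,c}e$, and the deformation in $t$ gives it a Poisson bracket, \cite{EG}. Let $\hbar$ be a variable and put
$$\bX_c=\bX_c(G,V)=\Spec\, eH_{0,\hbar^2c}\,e .$$
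This is a flat family over $\A^1=\Spec\C[\hbar]$, with fibre $V/G$ at $0$ and $X_c$ at $1$. Its coordinate ring is graded, with $V^*$ and $\hbar$ in degree $1$, and the bracket has degree $-2$. We call the resulting $\C^\times$-action \emph{dilation}. It identifies the locus $\hbar\neq0$ with $\C^\times\times X_c$.

By \cite{BG} the leaves of $X_c$ are locally closed and finite in number, and the irreducible closed Poisson subvarieties are the leaf closures. The leaves of $V/G$ are the varieties $\mathcal L_P=V^P_\circ/N(P)$. The action of $N(P)$ on $V^P_\circ$ is free. The complement of $V^P_\circ$ in $V^P$ has codimension at least $2$, so $V^P_\circ$ is simply connected.

For $p\in\Cusp(P)$ let $\ell_p\subset\bX_c(P,V_P)$ be the closure of the dilation orbit of $p$. It is a section of the map to $\A^1$. The locus in $\bX_c(P,V_P)$ where all brackets vanish is the union of the origin and the lines $\ell_p$.

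\subsection{Isomorphism of completions}\label{charts}
Let $x\in V^P_\circ$. The map $V/P\to V/G$ is \'etale at $x$. The following is \cite[Theorem 1.2.1]{Lo1}, restricted to spherical subalgebras at $t=0$.

\begin{theorem}
The isomorphism $\C[V/G]^{\wedge x}\cong\C[V/P]^{\wedge x}$ lifts to a $\C[[\hbar]]$-linear Poisson isomorphism
$$\C[\bX_c(G,V)]^{\wedge x}\cong\C[V^P]^{\wedge x}\,\widehat\otimes\,\C[\bX_c(P,V_P)]^{\wedge0}.$$
\end{theorem}

We call any such lift a \emph{chart} at $x$. A leaf $\Lf$ has label $(P,p)$ when the closure of $\C^\times\Lf$ in $\bX_c$ is given in a chart by $V^P\times\bigcup_{n\in N(P)}\ell_{np}$. The existence of a label will also come out of our proof.

\subsection{Graded Poisson deformations}\label{deform}
The next result combines Namikawa's universal Poisson deformation \cite{Na} with its identification for quotient singularities in \cite{Be}. The graded form is in \cite[\S\S2--3]{Lo2}.

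\begin{theorem}
Let $N\subset\Sp(U)$ be finite. Let $A$ be a non-negatively graded flat Poisson $\C[\hbar]$-algebra, with $\deg\hbar=1$ and bracket of degree $-2$. Then every graded Poisson isomorphism $A/\hbar A\cong\C[U]^N$ lifts to a graded $\C[\hbar]$-linear Poisson isomorphism $A\cong\C[\bX_{c'}(N,U)]$, for some $c'$.
\end{theorem}

\subsection{Inversion of adjunction}\label{ioa}
Let $\bY$ be a normal variety and $Y_0\subset \bY$ a reduced divisor such that $K_\bY+Y_0$ is $\mathbb Q$-Cartier. If the normalization of $Y_0$, equipped with the different, is klt, then $(\bY,Y_0)$ is plt near $Y_0$, \cite[Theorem 4.9]{Ko}. In that case $Y_0$ is normal, \cite[Proposition 5.51]{KM}. Quotient singularities are klt, and the different vanishes where $\bY$ and $Y_0$ are both smooth. This gives the form that we need.

\begin{theorem}
Let $\bY$ be a normal variety with $K_\bY\sim0$, and let $Y_0$ be a reduced Cartier divisor. Suppose that $Y_0$ is smooth in codimension one and that its normalization has quotient singularities. Then $Y_0$ is normal.
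\end{theorem}

\subsection{Rational Cherednik algebras}\label{rca}
Let $W\subset\GL(\h)$ be finite. The letter $s$ denotes a reflection in $W$, and $\alpha_s\in\h^*$ is an equation of its hyperplane. For $y\in\h$ let $p_y$ be the derivative $\partial_y$ if $t=1$, and the linear function $y$ on $\h^*$ if $t=0$. After rescaling $c$ on each conjugacy class, $H_{t,c}$ is generated by $W$, $\h^*$ and the commuting Dunkl operators
\begin{equation}\label{dunkl}
y=p_y-\sum_s c_s\frac{\alpha_s(y)}{\alpha_s}\,s .
\end{equation}
Over the complement $\h^{\rm reg}$ of the reflecting hyperplanes, $H_{1,c}$ becomes $D(\h^{\rm reg})\#W$ and $H_{0,c}$ becomes $\C[\h^{\rm reg}\times\h^*]\#W$.

For a parabolic subgroup $Q$ put $c_Q=\sum_{s\in Q}c_ss$, and let $c_Q(\chi)$ be the scalar by which it acts on $\chi\in\Irr Q$. The Euler element is $\eu=\sum x_iy_i+c_W$. At $t=0$ it is central, and it is a moment map for the Euler action. The subalgebras $\C[\h]^W$ and $\C[\h^*]^W$ are central at $t=0$ and act locally nilpotently by commutators at $t=1$. If $W$ is a reflection group, the map
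$$\Upsilon:\bX_c\longrightarrow\h/W\times\h^*/W\times\A^1$$
is finite and flat of degree $|W|$, \cite[Proposition 4.15]{EG}.

\section{Closures of symplectic leaves}\label{S3}

\subsection{Main result}\label{mainA}
We prove Theorem A in families. Fix a leaf $\Lf\subset X_c$ of dimension $2d$, and let $\bS\subset\bX_c$ be the closure of $\C^\times\Lf$.

\begin{theorem}
Let $(P,p)$ be the label of $\Lf$. For some $c'$ the normalization of $\bS$ is a Poisson morphism $\psi:\bX_{c'}(N_p,V^P)\to\bX_c(G,V)$ over $\A^1$. It commutes with dilations, and at $\hbar=0$ it is the natural map $V^P/N_p\to V/G$. In the Cherednik case it can be chosen equivariant for the Euler action.
\end{theorem}

Over $\hbar\neq0$ we have $\bS=\C^\times\times\overline\Lf$, so Theorem A follows on setting $\hbar=1$.

\subsection{The degeneration}
Let $\bY\to\bS$ be the normalization, and let $Y_0$ and $S_0$ be the scheme-theoretic fibres over $\hbar=0$. The grading extends to $\C[\bY]$, and so does the bracket, \cite{Ka}. The domain $\C[\bY]$ is finite over a connected non-negatively graded algebra. It is therefore non-negatively graded with degree zero part $\C$. In particular $Y_0$ is connected.

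The fibre $S_0$ is a Poisson subscheme of $V/G$ of pure dimension $2d$. So each of its irreducible components is the closure of a leaf $\mathcal L_P$ with $\dim V^P=2d$.

\subsection{Local structure}\label{local}
\begin{lemma}
Let $\mathcal L_P$ be dense in a component of $S_0$. Along the preimage of $\mathcal L_P$ the map $\bY\to\A^1$ is smooth and the bracket is nondegenerate on its fibres. The map $Y_0\to V/G$ is a finite \'etale cover over $\mathcal L_P$. A chart at $x\in V^P_\circ$ determines an injection $\beta_x$ from the fibre of this cover over the image of $x$ to $\Cusp(P)$.
\end{lemma}

\begin{proof}
Put $A=\C[\bX_c(P,V_P)]^{\wedge0}$. In the chart the ideal of $\bS$ is a Poisson ideal of $\C[V^P]^{\wedge x}\widehat\otimes A$. It is stable under the partial derivatives along $V^P$, so it is generated by a Poisson ideal $I\subset A$.

The completion of $\bS$ is reduced, of pure dimension $2d+1$, and has no $\hbar$-torsion. Hence $A/I$ is reduced, and finite and flat over $\C[[\hbar]]$. Such an algebra has no nonzero $\C[[\hbar]]$-linear derivations, so $I$ contains all brackets. By \ref{family}, $I$ is the ideal of a union of lines $\ell_p$.

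Normalization commutes with completion. So the completion of $\bY$ over $x$ is the disjoint union of the completions of $V^P\times\ell_p$ for these $p$. Each $\ell_p$ maps isomorphically to $\A^1$, and all the claims follow.
\end{proof}

\subsection{The special fibre}\label{special}
\begin{proposition}
We have $Y_0\cong V^P/N'$ over $V/G$, for a parabolic subgroup $P$ and a subgroup $N'\subset N(P)$.
\end{proposition}

\begin{proof}
Let $\bY^\circ\subset\bY$ be the preimage of the open subset of $\bS$ where the bracket has rank $2d$. It consists of $\C^\times\times\Lf$ and the preimages of the $2d$-dimensional leaves in $S_0$. Leaves have even dimension, so its complement has codimension at least $2$ in every fibre.

By Lemma \ref{local}, $\bY^\circ$ is smooth over $\A^1$ and has a relative symplectic form $\omega$. The form $\omega^d\wedge d\hbar$ vanishes nowhere on $\bY^\circ$, so $K_\bY\sim0$. The Cartier divisor $Y_0$ is smooth in codimension one. It has no embedded points because $\bY$ is normal, and so it is reduced.

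Every connected finite \'etale cover of $\mathcal L_P$ has the form $V^P_\circ/N'$. By Lemma \ref{local}, the normalization of $Y_0$ is therefore a disjoint union of varieties $V^P/N'$. Theorem \ref{ioa} now shows that $Y_0$ is normal. Being connected, it is irreducible.
\end{proof}

In particular $S_0$ is irreducible, which recovers a theorem of Martino \cite{Mar}. The isomorphism of the proposition is graded and Poisson, since it is so over $\mathcal L_P$.

\subsection{The relative group}
\begin{lemma}
The map $\beta_x$ does not depend on the chart. There is $p\in\Cusp(P)$ such that $N'=N_p$ and the image of $\beta_x$ is the orbit of $p$ for very general $x$.
\end{lemma}

\begin{proof}
Two charts differ by a Poisson automorphism which is the identity modulo $\hbar$. Its logarithm is a derivation of both the product and the bracket. So it preserves the ideal, generated by Pfaffians, of the locus where the bracket has rank at most $2d$. In characteristic zero a derivation preserving an ideal preserves each minimal prime over it. Thus the automorphism preserves each branch $V^P\times\ell_p$, and the first claim follows. Transporting a chart by $n\in N_G(P)$ now gives
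\begin{equation}\label{betaeq}
\beta_{nx}=n\circ\beta_x .
\end{equation}

Choose a countable algebraically closed field $k\subset\C$ over which all our data are defined, including the points of $\Cusp(P)$ and the isomorphism of \ref{special}. The $k$-generic points of $V^P$ form a single orbit of $\operatorname{Aut}(\C/k)$, and this group transports charts to charts. So the element $p=\beta_x(N'x)$ is the same for all $k$-generic $x$.

For such $x$ and $n\in N(P)$, the point $n^{-1}x$ is also $k$-generic. Hence \eqref{betaeq} gives $\beta_x(N'n^{-1}x)=np$. The points $N'n^{-1}x$ exhaust the fibre and $\beta_x$ is injective. So the image of $\beta_x$ is the orbit of $p$, and $np=p$ if and only if $n\in N'$.
\end{proof}

\subsection{Completion of the proof}
By Theorem \ref{deform}, the isomorphism $Y_0\cong V^P/N_p$ lifts to $\bY\cong\bX_{c'}(N_p,V^P)$. This gives $\psi$.

In the Cherednik case let $\eu'$ be the Euler element of $\bX_{c'}$. Then $\psi^*\eu$ has degree $2$ and agrees with $\eu'$ modulo $\hbar$. So $\psi^*\eu=\eu'+\hbar l+\hbar^2r$, where $r\in\C$ and $l$ is an $N_p$-invariant linear function on $V^P$. The space $U=(V^P)^{N_p}$ splits off as a factor of $\bX_{c'}$, and $\eu'$ is the sum of a nondegenerate quadratic form on $U$ and a function on the other factor. Translating $U$ by $\hbar u$ for a suitable $u\in U$, we may assume that $l=0$. Then $\psi$ intertwines the hamiltonian vector fields of $\eu'$ and $\eu$, so it is equivariant. \qed

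\section{Fixed loci}\label{S4}

\subsection{Reduction to leaves}\label{fixed}
Let $\tilde G\subset\Sp(V)$ be a finite group which contains $G$ as a normal subgroup and preserves $c$. Then $\Theta=\tilde G/G$ acts on $X_c$. Extend $c$ by zero to the symplectic reflections in $\tilde G\setminus G$. We have $H_{t,c}(\tilde G,V)=H_{t,c}(G,V)\otimes_{\C G}\C\tilde G$, and so $\bX_c(\tilde G,V)=\bX_c(G,V)/\Theta$.

The fixed locus $X_c^\Theta$ embeds as a closed subvariety of $X_c/\Theta$. It is a Poisson subvariety, because the hamiltonian vector fields of invariant functions commute with $\Theta$. This is the Poisson structure considered in \cite{Bo1}. The leaves of $X_c^\Theta$ are thus leaves of $X_c(\tilde G,V)$.

Let $(\tilde P,p)$ be the label of one of them. Its asymptotic cone lies in $(V/G)^\Theta$, so $\tilde PG=\tilde G$. Hence $N_{\tilde G}(\tilde P)/\tilde P$ is the group of transformations of $V'=V^{\tilde P}$ induced by the stabiliser of $V'$ in $G$. Let $N_p$ be the stabiliser of $p$ in this group. Theorem \ref{mainA} for $\tilde G$ gives the following.

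\begin{corollary}
The normalized closure of this leaf of $X_c^\Theta$ is isomorphic to $X_{c'}(N_p,V')$ for some $c'$, as a Poisson variety. When $\tilde G\subset\GL(\h)$ the isomorphism can be chosen equivariant for the Euler action.
\end{corollary}

\subsection{The principal component}\label{principal}
For the rest of this section we are in the setting of Theorem B, and we put $\h'=\h^\tau$. We identify $\h'^*$ with $\h^{*\tau}$. An invariant hermitian form shows that $\h'^*$ also contains regular vectors.

Over $\h^{\rm reg}/W$ the variety $X_c$ is $(\h^{\rm reg}\times\h^*)/W$. The image of $(\h'\cap\h^{\rm reg})\times\h'^*$ is a connected component of the fixed locus of $\tau$ there. Its closure is an irreducible component of $X_c^\tau$, and hence a leaf closure. The corresponding parabolic subgroup of $\langle W,\tau\rangle$ is $\langle\tau\rangle$, which meets $W$ trivially. The parameter vanishes on it, so there is just one zero-dimensional leaf, and $N_p=W'$.

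We obtain $\psi:\bX_{c'}(W',\h'\oplus\h'^*)\to\bX_c$, commuting with dilations and with the Euler action. In $\C[\bX_c]$, the subalgebras $\C[\h]^W$ and $\C[\h^*]^W$ are spanned by the homogeneous elements whose Euler weight is plus or minus their degree. Such elements are determined by their images modulo $\hbar$; compare \cite[\S4.3.1]{GL}. Hence $\psi^*$ acts on both subalgebras by restriction to $\h'$ and $\h'^*$.

\subsection{A trace identity}\label{trace}
For $a\in\h$, $b\in\h^*$ and $u\in\C$ put
$$R_u(a,b)=\C_a\otimes_{\C[\h]}H_{0,u^2c}\otimes_{\C[\h^*]}\C_b .$$
The triangular decomposition identifies this space with $\C W$. Each $z\in\C[\bX_c]$ acts on it by a matrix which is polynomial in $(a,b,u)$. If $(a,b)\in\h'\times\h'^*$ then $\tau$ acts too, by conjugation on $\C W$. Define $R'_u(a,b)\cong\C W'$ in the same way from $(W',c')$. The use of twisted traces in this setting comes from \cite{Bo2}.

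\begin{proposition}
For all $(a,b)\in\h'\times\h'^*$, $u\in\C$ and $z\in\C[\bX_c]$,
$$\tr\big(z\tau,R_u(a,b)\big)=\tr\big(\psi^*z,R'_u(a,b)\big).$$
\end{proposition}

\begin{proof}
Both sides are polynomial. So it is enough to work in a small classical neighbourhood of a point $(a_0,b_0,0)$ at which $a_0$ and $b_0$ are regular for $W$.

At that point $R$ is a sum of lines $\C w$, supported at the $|W|$ distinct points $W(a_0,wb_0)$ of $V/W$. Nearby, $R$ is therefore a sum of lines supported at distinct points $\zeta_w\in\bX_c$, and these vary continuously. They form a whole fibre of $\Upsilon$, since $\Upsilon$ has degree $|W|$. The operator $\tau$ permutes the lines by $w\mapsto\tau w\tau^{-1}$. On a line with $w\in W'$ it acts by a root of unity, which is $1$ by continuity. So the left side is $\sum_{w\in W'}z(\zeta_w)$.

In the same way the right side is $\sum_{w\in W'}z(\psi(\zeta'_w))$. By \ref{principal} the point $\psi(\zeta'_w)$ lies in the same fibre of $\Upsilon$ as $\zeta_w$. It is close to $W(a_0,wb_0)$, so it equals $\zeta_w$.
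\end{proof}

\subsection{Proof of Theorem B(1)}
On $R_1(0,0)=\C W$ the element $z$ acts by a bimodule endomorphism. On the block of $\chi$ it is the scalar $z(\zeta_\chi)$; this is the definition of $\zeta_\chi$, see \cite{Go}. Conjugation by $\tau$ permutes the blocks, and its trace on a stable block is $|\tilde\chi(\tau)|^2$. So Proposition \ref{trace} reads
$$\sum_{\chi\in\Irr W}|\tilde\chi(\tau)|^2z(\zeta_\chi)=\sum_{\varphi\in\Irr W'}\varphi(1)^2z(\psi(\zeta_\varphi)).$$
This holds for all $z$, which proves (1). \qed

\subsection{Proof of Theorem B(2)}
Let $a\in\h'\cap\h^{\rm reg}$. The fibres of $\bX_{c'}$ and $\bX_c$ over $a$ are $\h'^*\times\A^1$ and $\h^*\times\A^1$. By \ref{principal}, $\psi$ maps the first to the second. Combining dilations with the Euler action gives an action of $\C^\times$ which fixes $a$, has weight $2$ on $\h^*$ and $\h'^*$, and has weight $1$ on $\A^1$. The map $\psi$ is equivariant for it and is the inclusion at $\hbar=0$. So it has the form $\xi\mapsto\xi+\hbar^2\eta(a)$ for some $\eta(a)\in\h^*$.

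By \eqref{dunkl}, for $y\in\h'$ the coordinate $p_y$ acts on $R_1(a,0)=\C W$ by left multiplication by
$$\Omega(a)=\sum_sc_s\frac{\alpha_s(y)}{\alpha_s(a)}\,s .$$
Define $\Omega'(a)\in\C W'$ likewise. Since $a$ is regular, every polynomial in $p_y$ is the restriction of some $z$ to the fibre over $a$. Hence for all polynomials $\phi$,
\begin{equation}\label{gaudin}
\tr\big(\phi(\Omega(a))\tau,\C W\big)=\tr\big(\phi(\Omega'(a)+\langle\eta(a),y\rangle),\C W'\big).
\end{equation}

Take $y\notin K$ and $a=a_0+\epsilon y$, with $a_0$ general in $K$. As $\epsilon\to0$ we have $\epsilon\Omega(a)\to c_Q$ and $\epsilon\Omega'(a)\to c'_{Q'}$. The case of linear $\phi$ in \eqref{gaudin} shows that $\epsilon\langle\eta(a),y\rangle$ has a limit $r$. Rescaling $\phi$ and passing to the limit, we get
$$\tr\big(\phi(c_Q)\tau,\C W\big)=\tr\big(\phi(c'_{Q'}+r),\C W'\big)=[W':Q']\sum_{\varphi\in\Irr Q'}\phi\big(c'_{Q'}(\varphi)+r\big).$$

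For $q\in Q$, the trace of $w\mapsto q\tau w\tau^{-1}$ on $\C W$ is $|W'|$ if $q\tau$ is $W$-conjugate to $\tau$, and is zero otherwise. In the first case $q\tau$ and $\tau$ both fix vectors that are regular for $Q$. They are then conjugate under $Q$, by \cite[Theorem 6.4]{Sp}. Since $C_Q(\tau)=Q'$, it follows that
$$\tr\big(\phi(c_Q)\tau,\C W\big)=[W':Q']\tr\big(\phi(c_Q)\tau,\C Q\big)=[W':Q']\sum_{\chi\in\Irr Q}|\tilde\chi(\tau)|^2\phi(c_Q(\chi)).$$
Comparing the last two displays proves (2). \qed

\subsection{Examples}
Take $c=1$, and let $\tau$ be a Coxeter element divided by its eigenvalue $\exp(2\pi\sqrt{-1}/h)$, where $h$ is the Coxeter number. Then $W'$ is cyclic of order $h$ and $Q=W$. For $W=\mathfrak S_n$ only the hooks contribute, and the numbers in Theorem B(2) are $\binom n2-nj$ for $0\le j<n$. For $W$ of type $B_2$ they are $4,0,0,-4$. Up to an affine change, these are the exponents of $q$ in the Frobenius eigenvalues $1,q,\dots,q^{n-1}$ and $1,q,-q,q^2$ of the corresponding Deligne--Lusztig varieties. This is the kind of agreement predicted in \cite{Bo3}.

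\section{Harish-Chandra series in category $\OO$}\label{S5}

In this section $W$ is a complex reflection group and $H=H_{1,c}(W)$. We fix $(P,L)$ as in Theorem C and put $\h'=\h^P$, $\h'_\circ=\h^P_\circ$ and $N=N_L$. The complement of $\h'_\circ$ in $\h'$ is the union of a finite set $\mathcal A$ of hyperplanes. For $K\in\mathcal A$ choose an equation $\alpha_K$, and let $N_K\subset N$ be the pointwise stabiliser, a cyclic group.

Put $\delta=\sum_{w\in W}w\big(\prod_{s\notin P}\alpha_s\big)^{|W|}\in\C[\h]^W$. The terms with $w\notin N_W(P)$ vanish on $\h'$, and the others are equal. So the zero set of $\delta$ in $\h'$ is $\bigcup_{K\in\mathcal A}K$.

\subsection{The bimodule $\M$}\label{bimodule}
The Cherednik algebra of $(P,\h)$ is $D(\h')\otimes H_{1,c}(P,\h_P)$. It acts on $D(\h'_\circ)\otimes L$. Each $\alpha_s$ with $s\notin P$ acts invertibly there, being the sum of a unit and a commuting nilpotent operator. Let
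$$\M=\Fun_P\big(W,D(\h'_\circ)\otimes L\big)$$
be the space of functions with $F(pw)=pF(w)$ for $p\in P$. The formulas of \cite[Theorem 3.2]{BE}, written for the operators \eqref{dunkl}, make it an $H$-module:
\begin{equation}\label{BE}
\begin{gathered}
(w'F)(w)=F(ww'),\qquad (xF)(w)=(wx)F(w),\\
(yF)(w)=\underline{wy}\,F(w)-\sum_{s\notin P}c_s\frac{\alpha_s(wy)}{\alpha_s}F(sw).
\end{gathered}
\end{equation}
Here the underline denotes the Dunkl operator for $P$.

For $n\in N_W(P)$ fixing the class of $L$, choose an isomorphism $\phi_n:L\to L$ which intertwines the action of $n$ on $H_{1,c}(P,\h_P)$. Put $(Fn)(w)=(n\otimes\phi_n)^{-1}F(nw)$. These operators commute with $H$ and give a right action of a twisted group algebra $\C_\gamma N$. The class $\gamma$ is the Clifford cocycle of $L$. Together with right multiplication by $D(\h'_\circ)$, they make $\M$ a free right module of finite rank over the simple algebra
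$$\D=D(\h'_\circ)\#_\gamma N.$$

We filter $\M$ by the order of differential operators. Let $h\in D(\h')$ be the Euler vector field. By \eqref{BE}, $\eu$ acts on the values of $F$ as the sum of $h$ and the Euler element of $P$. So, up to an additive constant, the operator $F\mapsto\eu F-Fh$ defines a $\Z$-grading on $\M$. For homogeneous $g\in\C[\h^*]^W$ put $g'=g|_{\h'^*}$. Then $g$ acts on $\M$ as a matrix differential operator with scalar principal symbol $g'$.

\subsection{The primitive quotient}\label{quotient}
Let $B$ be the image of $H$ in $\End_\D(\M)$. The following is a standard consequence of \cite{BE}; compare \cite{Wi,LS}.

\begin{lemma}
We have $B[\delta^{-1}]=\End_\D(\M)$.
\end{lemma}

\begin{proof}
It is enough to check this after completing at the points of $\h/W$. Both sides are supported on the image of $\h'_\circ$, so let $a\in\h'_\circ$. By \cite[Theorem 3.2]{BE}, $H^{\wedge a}$ is the algebra of matrices of size $[W:P]$ over the completion of $D(\h')\otimes H_{1,c}(P,\h_P)$.

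The completion of $\M$ has one summand for each point of $Wa\cap\h'=N(P)a$. Each summand has the form $\Fun_P(W,D(\h')^{\wedge a}\otimes L')$, where $L'$ is the corresponding conjugate of $L$. The group $N$ permutes the summands freely. So the completion of $\End_\D(\M)$ is the product of the algebras of matrices of size $[W:P]$ over $D(\h')^{\wedge a}\otimes\End L'$, with $L'$ running over the distinct conjugates of $L$. These are pairwise non-isomorphic simple modules, so $H^{\wedge a}$ maps onto the product.
\end{proof}

A simple module $X\in\OO$ is in the series of $(P,L)$ if its support is $W\h'$ and its Bezrukavnikov--Etingof restriction to $P$ is a sum of conjugates of $L$. Every simple module lies in one series, \cite{LS}. For such $X$ the completions above show that $H$ acts through $B$. Since $B[\delta^{-1}]$ is simple and $X$ has no $\delta$-torsion, $B$ acts faithfully. Thus $B=H/J$. Every primitive ideal of $H$ is the annihilator of a simple module in $\OO$, \cite[Corollary 6.6]{Gi}, so it has this form.

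\subsection{The relative Cherednik algebra}
A \emph{parameter} is a family $c'_K\in\C_\gamma N_K$, $K\in\mathcal A$, which is equivariant under conjugation by $N$. Let $H'\subset\D$ be generated by $\C_\gamma N$, $\h'^*$ and the commuting operators
$$y'=\partial_y-\sum_{K\in\mathcal A}\frac{\alpha_K(y)}{\alpha_K}\,c'_K,\qquad y\in\h'.$$
This is a rational Cherednik algebra of $(N,\h')$, twisted by $\gamma$ as in \cite{Ch}. The scalar parts of the $c'_K$ affect only its embedding in $\D$, not its defining relations. We have $h\in H'$ and $H'[\delta^{-1}]=\D$. For $g\in\C[\h^*]^W$ we regard $g'$ as a polynomial in the $y'$, and we set
$$\ad_g(F)=gF-Fg',\qquad F\in\M.$$

\subsection{Main result}\label{mainC}
We say that a subspace of $\M$ has \emph{bounded poles} if, for some $r$, the principal symbols of all its elements become polynomial after multiplication by $\delta^r$.

\begin{theorem}
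There is a parameter $c'$ and an $(H,H')$-subbimodule $M\subset\M$ with bounded poles such that $M[\delta^{-1}]=\M$.
\end{theorem}

We treat the case $\dim\h'=1$ in \ref{diffmod}--\ref{rankone}, and glue in \ref{glue}. Theorem C is deduced in \ref{proofC}.

\subsection{Rank one: a difference module}\label{diffmod}
Suppose that $\h'$ is a line, with coordinate $x$ and dual coordinate $\xi$. Then $N$ is cyclic of some order $m$, and $h=x\partial$. Number the primitive idempotents $e_j$ of $\C_\gamma N$, $j\in\Z/m\Z$, so that $e_{j+1}x^{-1}=x^{-1}e_j$. A parameter is an element $c'=\sum k_je_j$. We have $y'=x^{-1}(h-c')$, and so
\begin{equation}\label{ym}
y'^{\,m}e_0=x^{-m}\prod_{j=0}^{m-1}(h-j-k_j)\,e_0 .
\end{equation}
Choose a homogeneous $g\in\C[\h^*]^W$ with $g'=\xi^k$ and $k>0$. Then $m$ divides $k$.

The space $\M e_0$ is a free graded module over $e_0\D e_0=\C[h][x^{\pm m}]$. Let $\KK=\C(h)[x^{\pm m}]$, a graded division ring, and put
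$$E=\M e_0\otimes_{e_0\D e_0}\KK,\qquad \QQ=\End_\KK(E).$$
Nonzero polynomials in $\eu$ are invertible in $\QQ$. Each graded component $\QQ_i$ is finite dimensional over $\C(\eu)$, and $\QQ_0$ is a product of matrix algebras over this field. The element $g$ acts injectively because of its symbol, so it is invertible in $\QQ$. Let $C\subset\QQ$ be its centralizer.

\begin{lemma}
Multiplication $\C(\eu)\otimes C\to\QQ$ is bijective.
\end{lemma}

\begin{proof}
By Lemma \ref{quotient}, $\QQ=\C(\eu)B[\delta^{-1}]$. The element $g^{\deg\delta}\delta^k\in B$ has degree $0$ and is invertible in $\QQ_0$. Its inverse is a polynomial in it over $\C(\eu)$. Hence $\delta^{-1}\in\C(\eu)B$, and $\QQ=\C(\eu)B$.

Let $\sigma$ be conjugation by $g$, so that $\sigma(\eu)=\eu+k$. For $b\in B$, the element $(\sigma-1)^nb$ is the $n$-fold commutator of $g$ with $b$, multiplied by $g^{-n}$. It vanishes for large $n$. By Newton's interpolation formula, an element killed by a power of $\sigma-1$ lies in $\C[\eu]C$. This proves surjectivity.

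For injectivity, take a shortest nontrivial relation over $\C(\eu)$ between $\C$-linearly independent elements of $C$, with one coefficient equal to $1$. Applying $\sigma-1$ gives a shorter relation. So all coefficients are fixed by $\sigma$. They are then constants, which is a contradiction.
\end{proof}

\subsection{Rank one: the parameters}\label{params}
For a homogeneous element $x^{mi}a(h)\neq0$ of $\KK$, let $\dv$ denote the divisor of $a$, pushed forward to $\C/m\Z$. This is additive on products. Let $M(c')\subset\M$ be the space of elements killed by a power of $\ad_g$. It is a graded $(H,H')$-subbimodule, because $g$ and $g'$ act locally nilpotently by commutators on $H$ and $H'$.

\begin{lemma}
There is an effective divisor $\Sigma$ of degree $m$ on $\C/m\Z$ such that $M(c')\neq0$ if and only if $\sum_j[j+k_j]=\Sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{diffmod} we have $\QQ_0=\C(\eu)\otimes C_0$ as algebras. So $C_0$ is semisimple, and a primitive idempotent $\epsilon\in C_0$ remains primitive in $\QQ_0$. Thus $\epsilon E$ has rank one over $\KK$.

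Since $\C[h]$ is a principal ideal domain, $\epsilon E\cap\M e_0$ is freely generated over $\C[h][x^{\pm m}]$ by a homogeneous element $S$. This submodule is stable under $g$. So $gS=SA$ with $A=x^{-k}a(h)$, where $a$ is a polynomial. Comparing symbols shows that $a$ is monic of degree $k$.

The generator $S$ identifies $\epsilon\QQ\epsilon$ with $\KK$. By Lemma \ref{diffmod}, the subalgebra $\epsilon C\epsilon$ is one-dimensional in each degree divisible by $m$. It contains $A$. Hence $A=A_1^{k/m}$, where $A_1=x^{-m}b(h)$ and $b$ is a monic rational function of degree $m$. Put $\Sigma=\dv A_1=\frac mk\dv A$. This divisor has integer coefficients by the first expression, and it is effective by the second.

Suppose that $\sum_j[j+k_j]=\Sigma$. Then the polynomial in \eqref{ym} equals $b(h)u(h)/u(h-m)$ for some rational function $u$. This says that $y'^{\,m}e_0=u^{-1}A_1u$, so $gSu=Sug'$. Choose a polynomial $v(h)\ne0$ with $Suv\in\M e_0$. Then $\ad_g^n(Suv)$ is $Su$ times the $n$-fold commutator of $g'$ with $v$, which vanishes for large $n$. So $M(c')\neq0$.

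Conversely, suppose that $M(c')\ne0$. Multiplying by a power of $x$, we find $M(c')e_0\neq0$. So there is a homogeneous $S'\neq0$ in $E$ with $gS'=S'g'$. As $\epsilon\QQ S'\neq0$, Lemma \ref{diffmod} gives a homogeneous element of $\epsilon C$ which does not kill $S'$. Applying it, we may assume that $S'=Su$ with $u\in\KK$ homogeneous. Then $g'e_0=u^{-1}Au$, and taking divisors in \eqref{ym} gives $\sum_j[j+k_j]=\Sigma$.
\end{proof}

\subsection{Rank one: the poles}\label{rankone}
\begin{lemma}
If $M(c')\neq0$, then $M(c')$ has bounded poles and $M(c')[x^{-m}]=\M$.
\end{lemma}

\begin{proof}
Write $\M=U\otimes D(\C^\times)$, where $U=\Fun_P(W,L)$ is graded and finite dimensional. On the left, $g$ acts as $\partial^k+T(x)\partial^{k-1}+\cdots$, where $T(x)$ is an endomorphism of $U[x^{\pm1}]$ of degree $-1$. On $\M e_j$, the element $g'$ acts on the right as a scalar operator $\partial^k+a_jx^{-1}\partial^{k-1}+\cdots$.

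Let $F\in\M e_j$ be homogeneous with symbol $f\xi^n$, where $f\in U[x^{\pm1}]$ has degree $i$. Then $\ad_gF$ has order at most $n+k-1$, and its coefficient in that order is
$$k\,df/dx+\big(T(x)-a_jx^{-1}\big)f .$$
Identify each graded component of $U[x^{\pm1}]$ with $U$ using powers of $x$. This map then lowers the degree by one and has the form $ki+T_j$, where $T_j\in\End U$ does not depend on $i$ or $n$. So there is $i_0$ such that it is injective for all $i\le i_0$ and all $j$. If $i\le i_0$, no power of $\ad_g$ kills $F$. This bounds the poles.

The space $M(c')[x^{-m}]$ is a nonzero $(H,\D)$-subbimodule of $\M$. Left and right multiplication by $\delta$ commute and differ by a locally nilpotent operator, so this subbimodule is stable under $\delta^{-1}$ on the left. By Lemma \ref{quotient} and the simplicity of $\D$, it is all of $\M$.
\end{proof}

\subsection{Proof of Theorem \ref{mainC}}\label{glue}
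We return to the general case. For $K\in\mathcal A$ let $Q=Q_K\subset W$ be its pointwise stabiliser. Then $\h^Q=K$ and $\h'=K\oplus(\h_Q)^P$, the second summand being a line. Let $\M_K$ be the bimodule of \ref{bimodule} for the group $Q$ acting on $\h_Q$. Its relative group is $N_K$. In \ref{diffmod} we use, up to a scalar, the restriction of one homogeneous $W$-invariant $g$ which vanishes on none of the lines $(\h_Q^*)^P$.

{\it Step 1: the parameter.} Let $\Sigma_K$ be the divisor of Lemma \ref{params}, and let $m=|N_K|$. The stabiliser of $K$ in $N$ centralizes $N_K$. So it acts on $\C_\gamma N_K$ through the shifts $e_j\mapsto e_{j+i}$, with $i$ running over a subgroup $m_0\Z/m\Z$, where $m_0$ divides $m$.

By transport of structure, this action preserves the set of $c'$ with $M(c')\ne0$. By Lemma \ref{params}, $\Sigma_K$ is therefore invariant under translation by $m_0$, so it is a sum of $m_0$ orbits. Choose $k_0,\dots,k_{m_0-1}$ so that the $j+k_j$ represent these orbits, and extend periodically. The resulting $c'_K$ is invariant under the stabiliser of $K$. Making one such choice in each $N$-orbit on $\mathcal A$ gives a parameter $c'$. The subbimodules $M_K=M(c'_K)\subset\M_K$ are nonzero and are permuted by $N$.

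{\it Step 2: local conditions.} Let $\Lambda_K$ be the local ring of $\h'$ at the generic point of $K$. Put
$$\tilde M_K=(D(K)\otimes M_K)\Lambda_K\ \subset\ \Fun_P\big(Q,D(\h')\otimes L\big)\otimes_{\C[\h']}\C(\h').$$
This is an Ore localization of $D(K)\otimes M_K$. It is stable under the Cherednik algebra of $(Q,\h)$ on the left. On the right it is stable under $\Lambda_K$, $\C_\gamma N_K$ and the operators $\partial_y-\alpha_K(y)\alpha_K^{-1}c'_K$. By Lemma \ref{rankone}, its symbols have poles of bounded order along $K$. Also, every element of the ambient space is carried into $\tilde M_K$ by right multiplication by a power of $\alpha_K$.

We claim that $\tilde M_K$ is stable under $\alpha_s^{-1}$ on the left, for $s\notin Q$. Indeed, the operator $\alpha_s$ is $\Lambda_K$-linear for the right action. On each element it is annihilated by a power of $\prod_{q\in Q}(X-q\alpha_s|_{\h'})$, whose coefficients act on the right. Each $q\alpha_s$ restricts to $\alpha_s|_K\neq0$ on $K$, so the constant term of this polynomial is a unit of $\Lambda_K$. The claim follows.

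{\it Step 3: the bimodule.} For $F\in\M$ and $w\in W$, define a function on $Q$ by $F_w(q)=F(qw)$. Let
$$M=\{F\in\M:\ F_w\in\tilde M_K\text{ for all }K\in\mathcal A\text{ and }w\in W\}.$$
By \eqref{BE}, $M$ is stable on the left under $W$ and $\h^*$. Separating the reflections in $Q$ from the others gives
$$(yF)_w=(wy)_Q\,F_w-\sum_{s\notin Q}c_s\,\alpha_s(wy)\,\alpha_s^{-1}F_{sw},$$
where $(wy)_Q$ is the Dunkl operator for $Q$. So $M$ is stable under $\h$, by Step 2.

On the right, $M$ is stable under $\h'^*$, and under $\C_\gamma N$ by Step 1. For each $K$, the operator $y'$ differs from $\partial_y-\alpha_K(y)\alpha_K^{-1}c'_K$ by a sum of products of elements of $\C_\gamma N$ with elements of $\Lambda_K$. So $M$ is stable under $y'$ too.

Thus $M$ is an $(H,H')$-subbimodule. There are only finitely many conditions, so Step 2 shows that $M$ has bounded poles and that $M[\delta^{-1}]=\M$. \qed

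\subsection{Proof of Theorem C}\label{proofC}
{\it Step 1: finiteness.} For some $r$ we have $\gr M\subset\Fun_P(W,L)\otimes\delta^{-r}\C[\h'\times\h'^*]$. The space on the right is a finitely generated $\C[\h'\times\h'^*]$-module. Hence $M$ is finitely generated over $H'$.

On the left, $\C[\h^*]^W$ acts on this space through restriction to $\h'^*$. After filtering $L$ by Euler weight, $\C[\h]^W$ acts through restriction to $\h'$. So the space is finitely generated over $\C[\h]^W\otimes\C[\h^*]^W$, and $M$ is finitely generated over $H$.

{\it Step 2: nilpotence.} Here we adapt an argument from \cite{BC}. The bimodule $M$ is graded, because $\eu\in H$ and $h\in H'$. For homogeneous $F\neq0$ in $M$, the sum of the degree and the order of $F$ is the degree of the coefficients of its symbol. By the bound on poles, this sum is bounded below.

Let $g\in\C[\h^*]^W$ be homogeneous of degree $k>0$. Then $\ad_g$ lowers the degree by $k$ and raises the order by at most $k-1$. So $\ad_g$ is locally nilpotent on $M$.

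Put $M^*=\Hom_{H'}(M,H')$, a finitely generated left $H'$-module. The operator $\phi\mapsto g'\phi-\phi g$ is locally nilpotent on $M^*$. This follows by evaluating on finitely many generators of $M$ and using the Leibniz rule.

{\it Step 3: the context.} The space $MM^*$ lies in $\End_\D(\M)=B[\delta^{-1}]$, and it is a finitely generated left $B$-module. So $MM^*\delta^r\subset B$ for some $r$. Put $M^\vee=M^*\delta^rB\subset M^*$. Composition gives bimodule maps
$$M\otimes_{H'}M^\vee\to B,\qquad M^\vee\otimes_BM\to H',$$
which form a Morita context. After inverting $\delta$ it becomes the Morita equivalence between $\End_\D(\M)$ and $\D$. In particular the trace ideals are nonzero. This proves (1).

If $J$ is maximal, then $B$ is simple and $MM^\vee=B$. By the dual basis lemma, $M$ is then projective over $H'$ and $B=\End_{H'}(M)$. This proves (3).

{\it Step 4: categories $\OO$.} A finitely generated module over $H$ or $H'$ lies in $\OO$ if and only if the augmentation ideal of $\C[\h^*]^W$ acts locally nilpotently, through $g\mapsto g'$ in the case of $H'$. By Steps 1 and 2, the functors $M\otimes_{H'}-$ and $M^\vee\otimes_B-$ therefore map $\OO(H')$ to $\OO^J$ and back.

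The support of a module in category $\OO$ is a union of strata. So the two torsion subcategories consist of the modules killed by a power of $\delta$. By Step 3, both functors become exact after inverting $\delta$, and so they descend to the quotient categories. The maps of the context become isomorphisms there. This proves (2). \qed

\section{Problems}\label{S6}

\noindent{\bf Problem 1: The parameters of the other leaves.} Theorem B computes $c'$ only for the principal component of a regular automorphism. Find a formula for every leaf, and compare it with the parameters of the Hecke algebras attached to $d$-cuspidal pairs.
\medskip

\noindent{\bf Problem 2: Morita equivalence.} The parameter in Theorem C can be changed by integer shifts and permutations, as Lemma \ref{params} shows. For which $J$ can it be chosen so that the context is an equivalence? For these $J$ the category $\OO^J$ is itself a category $\OO$, and hence a highest weight category.
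\medskip

\noindent{\bf Problem 3: Other symplectic reflection algebras.} Theorem A holds for every finite $G\subset\Sp(V)$, whereas the proof of Theorem C uses Dunkl operators and the Euler grading. Does Theorem C hold for all $G$?

\begin{thebibliography}{GGOR}
\bibitem[Be]{Be} G. Bellamy, \emph{Counting resolutions of symplectic quotient singularities}, Compos. Math. 152 (2016).
\bibitem[BMS]{BMS} G. Bellamy, R. Maksimau and T. Schedler, \emph{Singularities in Calogero--Moser varieties}, preprint.
\bibitem[BST]{BST} G. Bellamy, T. Schedler and U. Thiel, \emph{Hyperplane arrangements associated to symplectic quotient singularities}, Banach Center Publ. 116 (2018).
\bibitem[BC]{BC} Yu. Berest and O. Chalykh, \emph{Deformed Calogero--Moser operators and ideals of rational Cherednik algebras}, Comm. Math. Phys. 400 (2023).
\bibitem[BE]{BE} R. Bezrukavnikov and P. Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. 14 (2009).
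\bibitem[Bo1]{Bo1} C. Bonnaf\'e, \emph{Automorphisms and symplectic leaves of Calogero--Moser spaces}, J. Aust. Math. Soc. 115 (2023).
\bibitem[Bo2]{Bo2} C. Bonnaf\'e, \emph{Regular automorphisms and Calogero--Moser families}, Rev. Un. Mat. Argentina 65 (2023).
\bibitem[Bo3]{Bo3} C. Bonnaf\'e, \emph{Calogero--Moser spaces vs unipotent representations}, Pure Appl. Math. Q.
\bibitem[BM]{BM} C. Bonnaf\'e and R. Maksimau, \emph{Fixed points of smooth Calogero--Moser spaces}, Ann. Inst. Fourier 71 (2021).
\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764.
\bibitem[BG]{BG} K. A. Brown and I. Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003).
\bibitem[Ch]{Ch} T. Chmutova, \emph{Twisted symplectic reflection algebras}, preprint (2005).
\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).
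\bibitem[Gi]{Gi} V. Ginzburg, \emph{On primitive ideals}, Selecta Math. 9 (2003).
\bibitem[GGOR]{GGOR} V. Ginzburg, N. Guay, E. Opdam and R. Rouquier, \emph{On the category $\OO$ for rational Cherednik algebras}, Invent. Math. 154 (2003).
\bibitem[Go]{Go} I. Gordon, \emph{Baby Verma modules for rational Cherednik algebras}, Bull. London Math. Soc. 35 (2003).
\bibitem[GL]{GL} I. Gordon and I. Losev, \emph{On category $\OO$ for cyclotomic rational Cherednik algebras}, J. Eur. Math. Soc. 16 (2014).
\bibitem[Ka]{Ka} D. Kaledin, \emph{Normalization of a Poisson algebra is Poisson}, Proc. Steklov Inst. Math. 264 (2009).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[Lo1]{Lo1} I. Losev, \emph{Completions of symplectic reflection algebras}, Selecta Math. 18 (2012).
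\bibitem[Lo2]{Lo2} I. Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).
\bibitem[LS]{LS} I. Losev and S. Shelley-Abrahamson, \emph{On refined filtration by supports for rational Cherednik categories $\OO$}, Selecta Math. 24 (2018).
\bibitem[Mak]{Mak} R. Maksimau, \emph{Symplectic leaves of Calogero--Moser spaces of type $G(\ell,1,n)$}, preprint.
\bibitem[Mar]{Mar} M. Martino, \emph{The associated variety of a Poisson prime ideal}, J. London Math. Soc. 72 (2005).
\bibitem[Na]{Na} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).
\bibitem[Sp]{Sp} T. A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).
\bibitem[Wi]{Wi} S. Wilcox, \emph{Supports of representations of the rational Cherednik algebra of type $A$}, arXiv:1012.2585.
\end{thebibliography}

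\end{document}
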